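\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\am}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Hd}{\mathcal H}
\newcommand{\M}{\mathbf M}
\newcommand{\dd}{\partial}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}
\newtheorem*{thmquote}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}

\title{Tropical limits of special Lagrangians.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The amoeba of a special Lagrangian cycle in a torus fibration is its
projection to the base. There are constructions of special Lagrangians
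whose amoebas approach a given tropical variety as the fibers shrink.

We prove the converse for flat Calabi--Yau tori: special Lagrangian cycles
in a fixed homology class concentrate on a tropical variety, in every
dimension and codimension. For threefolds the amoebas converge to it in the
Hausdorff metric, apart from a bounded number of points. The bound comes
from a sharp Bogomolov--Gieseker type inequality for special Lagrangian cycles.
\end{abstract}

\section{Introduction.}
Let $\Gamma,\Lambda\subset\R^n$ be lattices. Put $B=\R^n/\Gamma$,
$F_t=\R^n/t\Lambda$ and $F=F_1$. The torus $X_t=B\times F_t$, with
coordinates $z=x+iy$, is a flat Calabi--Yau manifold with
$\omega=\sum dx_j\wedge dy_j$ and $\Omega=dz_1\wedge\dots\wedge dz_n$.
As $t\to0$, the projection $\pi:X_t\to B$ is the basic example of a collapsing
Strominger--Yau--Zaslow fibration \cite{SYZ}.

A {\em special Lagrangian cycle} of phase $\vartheta$ is an integral
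$n$-current $L$ without boundary calibrated by
$\operatorname{Re}(e^{-i\vartheta}\Omega)$, see \cite{HL}. It may have
singularities and multiplicities. We write $\|L\|$ for its volume measure
and $\M(L)$ for its mass.

\begin{defn}
The amoeba $\am\subset B$ of $L$ is the image under $\pi$ of the support of $L$.
\end{defn}

Matessi \cite{Ma} and Mikhalkin \cite{Mi} constructed Lagrangians whose
amoebas approximate tropical hypersurfaces and curves. Li \cite{L1} found a
special Lagrangian over the standard tropical hyperplane. For curves there
is the following result.

\begin{thmquote}[Chiu, Li, Lin \cite{CLL}]
Every locally planar tropical curve in $\R^n$ with unit weights is a Hausdorff
limit of rescaled amoebas of special Lagrangians in the Euclidean $T^*T^n$.
\end{thmquote}

The converse, or compactness, question asks whether limits of special
Lagrangians must be tropical. For $n=2$ it is a question about holomorphic
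curves. For $n\ge3$ it was taken up by Li \cite{L2}, who works in semi-flat
fibrations and gives criteria under which the limit is a one-dimensional
graph. We answer it in $X_t$ for limits of any dimension.

Fix a non-zero class $\gamma\in H_n(B\times F;\Z)$. Let
$\gamma_j\in H_{n-j}(B)\otimes H_j(F)$ be its components, let $k$ be the least
index with $\gamma_k\ne0$, and put $d=n-k$. Write $\Omega=\sum i^j\Omega_j$,
where the real form $\Omega_j$ has degree $j$ in $dy$. On $X_t$ we have
$\int_\gamma\Omega_j=t^jp_j$ with $p_j$ independent of $t$. We choose the
sign of $\gamma$ so that $p_k\ge0$.

For $n=3$ we need two more invariants. By Poincar\'e duality $\gamma_1$ is a
linear map $A$ of $\R^3$ with $A\Gamma\subset\Lambda$, and $\deg A$ denotes
the degree of the induced map $B\to F$. We denote by $m$ the degree of the
projection of $\gamma$ to $F$.

\begin{thm}\label{main}
Let $L_t\subset X_t$ be special Lagrangian cycles in the class $\gamma$, for a
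sequence $t\to0$. After passing to a subsequence, there is a $d$-dimensional
tropical variety $V\subset B$ of class $\gamma_k$ (see Definition \ref{trop})
with the following properties.
\begin{enumerate}
\item The measures $t^{-k}\pi_*\|L_t\|$ converge weakly to the weighted volume
measure $\mu_V$ of $V$.
\item If $n=3$, the amoebas of $L_t$ converge to $V$ in the Hausdorff metric,
except possibly when $k=1$ and $p_2=0$. In that case, for any neighborhood $W$
of $V$ and all small $t$, the part of $L_t$ over $B\smallsetminus W$ consists of
at most $\frac14\deg A-m$ fibers.
\end{enumerate}
\end{thm}

\begin{cor}
If $\gamma$ contains special Lagrangian cycles for arbitrarily small $t$, then
$\gamma_k$ is the class of a tropical variety.
\end{cor}

The exception in part 2 is necessary. There $L_t$ has the same phase as the
fibers, and any fiber may be added to it. To bound the number of such fibers
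we prove the next theorem, in which $\sigma_2$ is the second elementary
symmetric function of the eigenvalues.

\begin{thm}\label{ineq}
Let $n=3$ and $t>0$. Let $L\subset X_t$ be a special Lagrangian cycle of phase
$\pi/2$ and of degree zero over $B$. Then $A$ is symmetric,
\begin{equation}\label{two}
\Vol(\am)\le\frac{t^2\sigma_2(A)}4\Vol(B)\qquad\text{and}\qquad
m\le\frac{\deg A}{\max\{4,\,t^2\sigma_2(A)\}}.
\end{equation}
\end{thm}

\begin{rmk}
The constant $4$ cannot be increased in either inequality. Take
$\Gamma=\Lambda=\Z^3$, $t=1/\sqrt3$, and the two tori $y=\pm tx$ with opposite
orientations over $B$. Then $\am=B$, $A=2I$ and $m=2$.

Mirror symmetry matches $\gamma$ with the class of a rank zero object whose
first Chern class $D$ has $D^3=6\deg A$ and whose third Chern character is $m$.
For small $t$ the second inequality thus reads $\operatorname{ch}_3\le D^3/24$.
This is the bound on D4-brane charges in Denef and Moore \cite{DM}. Versions for
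semistable sheaves were deduced from the Bayer--Macr\`\i--Toda conjecture in
\cite[Corollary 3.3]{To} and \cite[Lemma B.3]{FT}. Our proof uses neither
mirror symmetry nor Floer theory.
\end{rmk}

For $d\le2$ there is also a local statement for curved metrics. Let
$U\subset\R^n$ be open and let $h$ be a continuous positive definite matrix
function on $U$. Identify the tangent spaces of $U\times F_t$ with $\C^n$ by
$(\dot x,\dot y)\mapsto h^{1/2}\dot x+ih^{-1/2}\dot y$. We call Calabi--Yau
structures on $U\times F_t$ {\em asymptotically semi-flat} if they differ from
the resulting metric and forms by $o(1)$, locally uniformly, as $t\to0$.

\begin{thm}\label{local}
Let $n$ be arbitrary and $d=n-k\in\{1,2\}$. Let $L_t\subset U\times F_t$ be special
Lagrangian cycles for asymptotically semi-flat structures, with masses $O(t^k)$
and phases tending to $k\pi/2$. Then every limit current $T_k$, defined by
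\eqref{limit}, is the current of a tropical variety in $U$, possibly empty.
\end{thm}

\begin{rmk}
The case $d=1$ of these results overlaps with \cite{L2}. We do not treat
singular fibers, and for $n\ge4$ we do not determine the Hausdorff limit.
\end{rmk}

\section{Tropical varieties as currents.}
We use slicing and the closure, constancy, deformation and isoperimetric
theorems for integral currents as they are stated in \cite[Chapter 4]{Fe}. The
integral tangent vectors of the base are the elements of the dual lattice
$\Lambda^*$.

\begin{defn}\label{trop}
A tropical variety of dimension $d$ is a locally finite polyhedral complex of
pure dimension $d$, with rational slopes and positive integer weights on its
$d$-cells, which is balanced. This means that at each $(d-1)$-cell the weighted
sum of the primitive directions of the adjacent $d$-cells, taken modulo that
$(d-1)$-cell, is zero.
\end{defn}

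Let $\tau$ be a unit tangent $d$-vector of a cell of $V$. Let $\beta$ be the
weight of the cell times the primitive element of $\bigwedge^k\Lambda$ in the
direction of the Hodge dual $*\tau$. The {\em current} of $V$ is the
vector-valued measure
\begin{equation}\label{form}
T=\tau\otimes\beta\;\Hd^d|_V .
\end{equation}
Its coordinates in a basis of $\bigwedge^k\Lambda$ are $d$-currents, and the
balancing condition says exactly that they have no boundary. We then call $T$
{\em closed}. The class of $V$ is the class of $T$ in $H_d(B)\otimes H_k(F)$,
and $\mu_V=|\beta|\Hd^d|_V$.

The next lemma is a tropical analogue of King's theorem \cite{Ki}, and it is
likewise proved by projecting to codimension one. For that case compare
Lagerberg \cite{La}.

\begin{lem}\label{poly}
Let $T$ be a closed current of the form \eqref{form}, where $V$ is a rectifiable
set with tangent $\tau$, and $\beta\in\bigwedge^k\Lambda$ is a positive multiple
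of $*\tau$ almost everywhere. Then $T$ is the current of a tropical variety.
\end{lem}

\begin{proof}
The cases $d=0$ and $d=n$ are clear. Under
$\bigwedge^k\Lambda\cong\bigwedge^d\Lambda^*$ the element $\beta$ becomes
$b=|b|\tau$, with $|b|$ bounded below. Let $Y$ be a compactly supported vector
field. Apply the closed current $b_I\tau\Hd^d|_V$ to $d(\iota_Ydx_I)$ and sum
over multi-indices $I$. We get $\int_V|b|\dv_\tau Y=0$, so $|b|\Hd^d|_V$ is a
stationary varifold. By the monotonicity formula its support $\bar V$ has locally
finite $\Hd^d$-measure.

Place the origin at a given point, and choose a small ball $D$ around it with
$\Hd^d(\bar V\cap\dd D)=0$. The linear $k$-planes missing $\bar V\cap\dd D$ form
an open set of full measure. Choose finitely many rational ones so that every
$d$-plane is transverse to at least one of them.

Let $K$ be one of these planes. Take linear coordinates $(x',x''_1,\dots,x''_k)$,
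integral on $\Lambda^*$, with $K=\{x'=0\}$. Push $\tau\otimes b\,\Hd^d|_{V\cap D}$
forward by $q_i=(x',x_i'')$, acting on both factors. Near $0\in\R^{d+1}$ the
result is closed, integer rectifiable and of codimension one. Hence it is the
boundary of a $BV$ function with values in $\bigwedge^d\Z^{d+1}$. Applying the
Hodge star we obtain a $\Z^{d+1}$-valued function whose derivative is
$$(q_i)_*\bigl(|b|\,(*q_i\tau)\otimes(*q_i\tau)\,\Hd^d|_{V\cap D}\bigr).$$
This measure is symmetric and positive semidefinite, so the function is the
gradient of a convex function. Near $0$ this gradient is bounded and so takes
finitely many values. Thus the convex function is a maximum of finitely many
affine functions with integer slopes. Its Hessian is carried by finitely many
rational hyperplanes and is normal to them.

By positivity nothing cancels in the push-forward. So for almost every
$x\in V$ near $0$ at which $\tau$ is transverse to $K$, the point $q_i(x)$ lies
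on one of these hyperplanes, and the hyperplane is parallel to $q_i\tau$. In
particular it is a graph over $x'$. Letting $i=1,\dots,k$ and then varying $K$,
we see that near $0$ almost all of $V$ lies in finitely many rational affine
$d$-planes. By the constancy theorem $\tau\otimes b$ is locally constant on each
plane away from the others. Hence $V$ is polyhedral, and it is balanced since
$T$ is closed.
\end{proof}

Let $L_t$ be integral $n$-cycles in $U\times F_t$ with $\M(L_t)=O(t^k)$, where $U$
is $B$ or an open subset of $\R^n$. Write the unit tangent $n$-vector of $L_t$ as
$\xi=\sum\xi_j$, where $\xi_j\in\bigwedge^{n-j}\R^n\otimes\bigwedge^j\R^n$ has $j$
factors along the fiber. For a subsequence we have weak limits
\begin{equation}\label{limit}
\mu=\lim t^{-k}\pi_*\|L_t\|,\qquad T_j=\lim t^{-k}\pi_*(\xi_j\|L_t\|),
\end{equation}
and $|T_j|\le\mu$.

\begin{lem}\label{integral}
We have $T_j=0$ for $j<k$. The current $T_k$ is closed and has the form
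\eqref{form}, with $V$ rectifiable and $\beta\in\bigwedge^k\Lambda\smallsetminus0$.
\end{lem}

\begin{proof}
Let $j\le k$ and let $s:F_t\to(\R/\Z)^j$ consist of $j$ of the coordinates given
by a basis of $t\Lambda$. Thus $|ds_i|=O(1/t)$. For almost every $a$ the
projected slice $Z_t(a)=\pi_*\langle L_t,s,a\rangle$ is an integral $(n-j)$-cycle in
$U$. Moreover $\int\M(Z_t(a))\,da=O(t^{k-j})$, and $t^{j-k}\int Z_t(a)\,da$ tends,
up to sign, to the corresponding coordinate of $T_j$. Call this limit $Z$.

Fix a test form $\alpha$ on $U$ and put $g_t(a)=t^{j-k}Z_t(a)(\alpha)$. Since
$\dd L_t=0$, for a smooth function $\psi$ we have
$$\int g_t\,\dd_1\psi\,da=\pm t^{j-k}L_t\bigl(\psi(s)\,ds_2\wedge\dots\wedge ds_j
\wedge d\alpha\bigr)=O(t)\sup|\psi|,$$
and similarly for the other derivatives. By the Poincar\'e inequality $g_t$ tends
to the constant $Z(\alpha)$ in $L^1$. Using a countable dense set of forms
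$\alpha$, we can therefore choose $a_t$ so that
$$\M(Z_t(a_t))=O(t^{k-j}),\qquad t^{j-k}Z_t(a_t)\to Z.$$

If $j=k$, then $Z$ is an integral cycle by the closure theorem. The tangent planes
of the different coordinates agree almost everywhere on the intersections of
their carriers, which gives \eqref{form}. If $j<k$, the masses tend to zero. By
the isoperimetric inequality, applied in balls after closing up along a small
boundary slice, $Z_t(a_t)(\alpha)=o(t^{k-j})$. Hence $Z=0$.
\end{proof}

\section{Hessian measure on $\am$.}\label{hess}
An oriented Lagrangian plane $\xi$ of phase $\vartheta$ has an oriented basis
$e^{i\theta_j}f_j$, where $f_j$ is a positive orthonormal basis of $\R^n$ and
$\sum\theta_j\equiv\vartheta$ modulo $2\pi$. The squared norm of $d\pi$ on this
plane is $\rho=\sum\cos^2\theta_j$. Differentiating the identity
$\prod(r\cos\theta_j+i\sin\theta_j)=\sum r^{n-j}i^j\Omega_j(\xi)$ at $r=1$ gives
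\begin{equation}\label{rho}
\rho=\operatorname{Re}\Bigl(e^{-i\vartheta}\sum_j(n-j)\,i^j\,\Omega_j(\xi)\Bigr).
\end{equation}

For the rest of this section $n=3$. Put $J=\Omega_0(\xi)=\prod\cos\theta_j$ and
$S_{ij}(\xi)=(dy_i\wedge*dx_j)(\xi)$. In the basis $f_j$ the matrix $S(\xi)$ is
diagonal, with entries $\sin\theta_1\cos\theta_2\cos\theta_3$ and its two cyclic
permutations. So it is symmetric. From \eqref{rho} and
$\Omega_0(\xi)-\Omega_2(\xi)=\cos\vartheta$ we get
\begin{equation}\label{alg}
\rho=\cos^2\vartheta+2J\cos\vartheta+2\sin\vartheta\,\tr S(\xi),\qquad
|S(\xi)|\le\rho,\qquad |J|\le\rho.
\end{equation}
For a special Lagrangian cycle $L$ define measures on the base by
$$\nu=\pi_*\|L\|,\qquad E=\pi_*(\rho\|L\|),\qquad S=\pi_*(S(\xi)\|L\|).$$
We shall see that $S$ is the Hessian of an analogue of the Ronkin function. For a
complex plane curve, that Hessian is a sum over the sheets of positive matrices of
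determinant one, and this bounds the area of the amoeba; see Passare and
Rullg{\aa}rd \cite{PR} and Mikhalkin and Rullg{\aa}rd \cite[Section 3]{MR}.
Lemma \ref{sheets} and the first inequality in \eqref{two} use their argument,
with $\sigma_2$ in place of the determinant.

\begin{lem}\label{ronkin}
Let $D$ be a ball or $\R^3$, and let $L$ be a special Lagrangian cycle in
$D\times F$ with $\pi_*L=0$. Then the number of sheets of $L$, counted with
multiplicity, is at least $2$ over almost every point of $\am$. There is a map
$v\in BV_{loc}(D,\R^3)$ with derivative $S$ and with values in $\Lambda$ outside
$\am$. Furthermore,
\begin{equation}\label{E}
E=\cos^2\vartheta\;\nu+2\sin\vartheta\,\dv v,\qquad |S|\le E,\qquad dx|_{\am}\le E.
\end{equation}
\end{lem}

\begin{proof}
By monotonicity, $\Hd^3$-almost every point of the support of $L$ has a tangent
plane and a positive integer multiplicity. By the area formula, the number of
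sheets is thus finite and positive almost everywhere on $\am$. It is even because
the signed count is zero.

Let $s:F\to\R/\Z$ be a coordinate. The cycle $(\pi,s)_*L$ has codimension one in
$D\times\R/\Z$ and has degree zero over $D$. So it is the boundary of an
integer-valued $BV_{loc}$ function $g$. For a suitable sign, the derivative of
$\pm\int g(x,s)\,ds$ is the corresponding row of $S$. Outside $\am$ the function
$g$ does not depend on $s$, and the integral is an integer. The three coordinates
together give $v$. Finally \eqref{E} follows from \eqref{alg}, since
$\pi_*(J\|L\|)=0$ and $\pi_*(|J|\,\|L\|)\ge dx|_\am$.
\end{proof}

Let $\K$ be the set of symmetric $3\times3$ matrices with $\tr M>0$ and
$\sigma_2(M)>0$. If $M^0$ is the trace-free part of $M$, then
\begin{equation}\label{lor}
\sigma_2(M)=\tfrac13(\tr M)^2-\tfrac12|M^0|^2 .
\end{equation}
Hence $\K$ is a Lorentz cone, and $\sqrt{\sigma_2}$ is superadditive on $\bar\K$.
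Since $|M|<\tr M$ on $\K$, the sum of any two eigenvalues of $M\in\K$ is positive.

\begin{lem}\label{sheets}
Suppose in Lemma \ref{ronkin} that $\vartheta=\pi/2$. Then $S$ takes values in
$\bar\K$, and the density $S_a$ of its absolutely continuous part satisfies
$\sigma_2(S_a)\ge4$ almost everywhere on $\am$. Outside $\am$ it vanishes.
\end{lem}

\begin{proof}
For this phase $\Omega_2(\xi)=J$. The eigenvalues of $S(\xi)$ then give
\begin{equation}\label{crit}
\tr S(\xi)=\rho/2,\qquad\sigma_2(S(\xi))=J^2,\qquad\det S(\xi)=J^2\,\Omega_3(\xi).
\end{equation}
So $S(\xi)\in\bar\K$. By the area formula, $S_a$ is the sum over the sheets of the
matrices $S(\xi)/|J|$. Each of them has $\sigma_2=1$, and there are at least two.
\end{proof}

Put $G(M)=\det M/\sigma_2(M)$ for $M\in\K$. This function is known to be concave,
see \cite{HS}. We need its supporting linear functions.

\begin{lem}\label{G}
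For $M\in\K$, the number $G(M)$ is the minimum of $\tr(Q^2M)$ over symmetric
matrices $Q$ of trace one. Also $G(M)\le\sqrt{\sigma_2(M)}$. For every such $Q$
and every Lagrangian plane $\xi$ of phase $\pi/2$,
\begin{equation}\label{supp}
\Omega_3(\xi)\le\tr(Q^2S(\xi)).
\end{equation}
\end{lem}

\begin{proof}
Let $M=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$. Then
$\tr(Q^2M)=\sum\lambda_iQ_{ii}^2+\sum_{i<j}(\lambda_i+\lambda_j)Q_{ij}^2$.
On the plane $\sum Q_{ii}=0$ the first sum has the positive definite matrix
$\left(\begin{smallmatrix}\lambda_1+\lambda_3&\lambda_3\\
\lambda_3&\lambda_2+\lambda_3\end{smallmatrix}\right)$, of determinant $\sigma_2(M)$.
So the minimum is attained at the critical point
$Q=\operatorname{cof}M/\sigma_2(M)$, and it equals $G(M)$. If $G(M)>0$ then $M$ is
positive definite, and Maclaurin's inequality gives the second claim. For $J\ne0$
inequality \eqref{supp} follows from \eqref{crit}, and planes with $J\neq0$ are dense.
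\end{proof}

\section{Proof of Theorems \ref{main} and \ref{local}: the limit is tropical.}

\subsection{Part 1 of Theorem \ref{main}.}
Since $L_t$ is calibrated, $\M(L_t)=|\sum_j(it)^jp_j|=t^kp_k+O(t^{k+1})$. Take the
limits \eqref{limit} and apply Lemma \ref{integral}. The form $\Omega_k$ takes the
value $\langle*\tau,\beta\rangle$ on $\tau\otimes\beta$. Therefore
$$p_k=t^{-k}\int_{L_t}\Omega_k=\int_V\langle*\tau,\beta\rangle\,d\Hd^d
\le\int_V|\beta|\,d\Hd^d\le\mu(B)=p_k .$$
Equality in the first inequality means that $\beta$ is a positive multiple of
$*\tau$. By Lemma \ref{poly}, $T_k$ is the current of a tropical variety $V$.
Equality in the second, together with $|T_k|\le\mu$, gives $\mu=\mu_V$. Pairing
with constant forms shows that $V$ has class $\gamma_k$. In particular $V$ is not
empty and $p_k>0$.

\subsection{Theorem \ref{local}.}
Lemma \ref{integral} applies again. Over compact sets, the tangent planes of $L_t$
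are within $o(1)$ of planes which are Lagrangian of phase $k\pi/2$ for the model
structure defined by $h$.

Contraction with $\omega$ annihilates a Lagrangian $n$-vector. As it lowers the
bidegree by $(1,1)$, it annihilates each component $\xi_j$, and hence also $T_k$.
If $\tau=f_1\wedge\dots\wedge f_d$ with orthonormal $f_j$, this says that
$\sum_{j\le d}\iota_{f_j}\tau\otimes\iota_{f_j}\beta=0$. So all $\iota_{f_j}\beta$
vanish, and $\beta=c\,{*\tau}$ with $c\ne0$.

Now use \eqref{rho} for the model structure, with $\vartheta=k\pi/2$. Only the terms
with $j\equiv k$ modulo $2$ and $j<n$ contribute. Since $d\le2$, they all have
$j\le k$. Those with $j<k$ vanish in the limit by Lemma \ref{integral}. As
$\rho\ge0$, the model form $\Omega_k$ is non-negative on $T_k$. Its value on
$\tau\otimes\beta$ is $c\,(\det h)^{-1/2}|h^{1/2}\tau|^2$. Thus $c>0$, and
Lemma \ref{poly} completes the proof.

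\section{Proof of Theorem \ref{ineq}: the two inequalities.}
Concavity of $G$ alone bounds $m$ only by a quantity of order $t^{-2}$. To get a
bound independent of $t$ we use the gap in Lemma \ref{sheets}, by comparing $S$
with the Hessian of the solution of an obstacle problem.

\subsection{An integral inequality.}

\begin{lem}\label{super}
Let $\phi$ be smooth, with $D^2\phi\in\K$ and $\sigma_2(D^2\phi)=1$, and let
$Q=\operatorname{cof}D^2\phi$. Then $\sum_{i,j}\dd_i\dd_j(Q^2)_{ij}\ge0$.
\end{lem}

\begin{proof}
The rows of $Q$ are divergence free, so the sum equals
$\sum_{i,j,l}\dd_jQ_{il}\,\dd_iQ_{jl}$. Rotate so that
$D^2\phi=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$ at the given point. There
$$\dd_lQ_{11}=\lambda_3\phi_{22l}+\lambda_2\phi_{33l},\qquad
\dd_lQ_{12}=-\lambda_3\phi_{12l},$$
and similarly for the other entries. The terms with $i,j,l$ distinct add up to
$2\phi_{123}^2$. The remaining terms form three groups, obtained by permuting the
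indices in
$$\Sigma=(\dd_1Q_{11})^2+(\dd_2Q_{12})^2+(\dd_3Q_{13})^2
+2\,\dd_1Q_{22}\,\dd_2Q_{12}+2\,\dd_1Q_{33}\,\dd_3Q_{13}.$$
Put $p=\phi_{111}$, $q=\phi_{122}$, $r=\phi_{133}$, $a=\lambda_3q$, $b=\lambda_2r$ and
$s=\lambda_2+\lambda_3>0$. Then
$$\tfrac12\Sigma=a^2+b^2+ab-\lambda_1s\,qr-p(\lambda_3^2q+\lambda_2^2r).$$
Differentiating the equation gives
$-sp=(\lambda_1+\lambda_3)q+(\lambda_1+\lambda_2)r$. Hence
$$\tfrac s2\Sigma=(s+\lambda_1+\lambda_3)a^2+(s+\lambda_1+\lambda_2)b^2
+2(s-\lambda_1)ab.$$
This quadratic form has positive diagonal entries. Its determinant is
$5\lambda_1s+s^2+\lambda_2\lambda_3=5+(\lambda_2-\lambda_3)^2$. So $\Sigma\ge0$.
\end{proof}

In the next two lemmas $u$ is the sum of a quadratic form $\frac12Px\cdot x$ and a
smooth $\Gamma$-periodic function. We assume that $D^2u\in\K$ everywhere and that
$\sigma_2(P)\le1$. Note that $P$ is the mean of $D^2u$, so $P\in\K$.

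\begin{lem}\label{obst}
There is a periodic $C^{1,1}$ function $w\ge0$, with non-empty zero set $Z$, such that
$\sigma_2(D^2u)\le1$ on $Z$, while outside $Z$ the function $\phi=u+w$ is smooth and
satisfies $D^2\phi\in\K$, $\sigma_2(D^2\phi)=1$.
\end{lem}

\begin{proof}
Put $\psi(r)=(3+\frac32r^2)^{1/2}$ and $\Phi(M)=\tr M-\psi(|M^0|)$. By \eqref{lor},
$\Phi(M)=0$ if and only if $M\in\K$ and $\sigma_2(M)=1$. On $\K$ the sign of $\Phi$ is
that of $\sigma_2-1$.

We first make $\Phi$ uniformly elliptic. Let $R>\max|D^2u|$. Let $\psi_R$ agree with
$\psi$ on $[0,R]$ and satisfy $\psi_R''=\chi\psi''$, where $\chi$ is a smooth compactly
supported cut-off with $0\le\chi\le1$. Then $\psi_R$ is convex, $0<\psi_R\le\psi$ and
$\sup\psi_R'<\sqrt{3/2}$. The eigenvalues of $M^0$ are at most $\sqrt{2/3}\,|M^0|$ in
absolute value. Therefore $\Phi_R(M)=\tr M-\psi_R(|M^0|)$ is smooth, concave and
uniformly elliptic, and $\Phi_R\ge\Phi$.

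Let $w$ be the infimum of the continuous periodic functions $\tilde w\ge0$ with
$\Phi_R(D^2(u+\tilde w))\le0$ in the viscosity sense. Such functions exist because
$\Phi_R(P)\le0$. Comparison with translates of the competitors shows that $w$ is
Lipschitz. By Perron's argument \cite[Section 4]{CIL}, $\phi=u+w$ is a supersolution,
and it is a solution outside $Z=\{w=0\}$. The set $Z$ is not empty, since otherwise we
could subtract a constant. On $Z$ the function $u$ touches $\phi$ from below, so
$\sigma_2(D^2u)\le1$ there.

In terms of the Pucci operators, $\mathcal M^-(D^2w)\le C$ and
$\mathcal M^+(D^2w)\ge-C$ everywhere. On $Z$ the second inequality holds because $w$ has
a minimum there. The Harnack inequality \cite[Theorem 4.3]{CC} gives $w\le C\delta^2$,
where $\delta=\dist(\cdot,Z)$. Viscosity solutions of concave uniformly elliptic equations
satisfy interior $C^{2,\alpha}$ estimates \cite[Theorem 6.6]{CC}. Hence $\phi$ is smooth
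outside $Z$, and by scaling $|\nabla w|\le C\delta$ and $|D^2w|\le C$ there. So
$w\in C^{1,1}$. These constants depend on $R$.

It remains to bound $|D^2\phi|$ outside $Z$ independently of $R$, for then
$\Phi(D^2\phi)=0$ when $R$ is large. Let $\Theta=\tr\exp(D^2\phi)$. Differentiating the
equation twice and using concavity, we see that the matrix
$(\Phi_R^{ij}\phi_{ijab})_{a,b}$ is positive semidefinite. The function $\tr\exp$ has
positive definite gradient and Hessian. Hence, locally with some $c>0$,
\begin{equation}\label{theta}
\Phi_R^{ij}\,\Theta_{ij}\ge c\,|D^3\phi|^2 .
\end{equation}

Take $x_l\notin Z$ with $\Theta(x_l)\to\sup\Theta$, and put $\delta_l=\delta(x_l)$. Let
$w_l(x)=\delta_l^{-2}w(x_l+\delta_lx)$. Define $u_l$ in the same way, after subtracting
from $u$ its tangent affine function at $x_l$. For a subsequence, $u_l\to u_\infty$
smoothly on the closed unit ball and $w_l\to w_\infty$ smoothly on compact subsets of the
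open ball. There is a point $z$ on the unit sphere with $0\le w_\infty(x)\le C|x-z|^2$.

For the solution $u_\infty+w_\infty$, the function $\Theta$ attains its maximum at the
center. By the strong maximum principle and \eqref{theta}, this solution has a constant
Hessian $M$. So $w_\infty$ is smooth up to $z$, and the bounds on it imply that
$N=D^2w_\infty(z)$ is positive semidefinite. Thus $M=H+N$, where $H$ is a value of $D^2u$.
Hence $M\in\K$, and $\Phi(M)\le\Phi_R(M)=0$ gives
$$1\ge\sigma_2(H+N)\ge\tr H\,\tr N-\tr(HN)\ge c_0\tr N.$$
Here $c_0>0$ is the minimum over $B$ of the sums of two eigenvalues of $D^2u$. So
$\sup\Theta=\tr\exp M$ is bounded in terms of $u$ alone. Since $\tr D^2\phi>0$, so is
$|D^2\phi|$.
\end{proof}

\begin{lem}\label{key}
Put $\kappa(s)=\sqrt s\,\max\{1-s,0\}$. Then
$$\int_BG(D^2u)\le\det P\,\Vol(B)+\int_B\kappa(\sigma_2(D^2u)).$$
\end{lem}

\begin{proof}
Take $w$, $\phi$ and $Z$ from Lemma \ref{obst}. On $B\smallsetminus Z$ the matrix
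$Q=\operatorname{cof}D^2\phi$ is smooth and bounded and has trace one. Let $\chi_r\ge0$
be a cut-off vanishing where $\delta\le r$ and equal to one where $\delta\ge2r$, with
$|D^j\chi_r|\le Cr^{-j}$ for $j\le2$. By Lemma \ref{super},
$\int\tr(Q^2D^2(\chi_rw))\ge0$. Outside $Z$ the difference $D^2(\chi_rw)-D^2w$ is uniformly
bounded and vanishes off $\{0<\delta<2r\}$. The volume of this set tends to zero with $r$.
Hence $\int_{B\smallsetminus Z}\tr(Q^2D^2w)\ge0$, and Lemma \ref{G} gives
$$\int_{B\smallsetminus Z}G(D^2u)\le\int_{B\smallsetminus Z}\tr(Q^2D^2u)
\le\int_{B\smallsetminus Z}\tr(Q^2D^2\phi)=\int_{B\smallsetminus Z}\det D^2\phi .$$
The determinant is a null Lagrangian, so $\int_B\det D^2\phi=\det P\,\Vol(B)$. Also
$D^2\phi=D^2u$ almost everywhere on $Z$. Therefore
$$\int_BG(D^2u)\le\det P\,\Vol(B)+\int_Z\bigl(1-\sigma_2(D^2u)\bigr)G(D^2u).$$
It remains to recall that $\sigma_2(D^2u)\le1$ on $Z$ and that $G\le\sqrt{\sigma_2}$.
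\end{proof}

\subsection{Application to the measure $S$.}
Apply Section \ref{hess} to the lift of $L$ to $\R^3\times F_t$. By the definitions of
$A$ and $m$,
$$S(B)=tA\Vol(B),\qquad\int_L\Omega_3=mt^3\Vol(F),\qquad
\deg A=\det A\,\frac{\Vol(B)}{\Vol(F)}.$$
In particular $A$ is symmetric and lies in $\bar\K$. Mollify $S$ at scale $\epsilon$ and
add $\epsilon I$. We obtain a smooth function $S_\epsilon$ with values in $\K$ and with mean
$tA+\epsilon I$. It tends to $S_a$ almost everywhere. Being symmetric and a derivative,
it is the Hessian of a quadratic form plus a periodic function.

Since $\sigma_2$ is a null Lagrangian, Lemma \ref{sheets} and Fatou's lemma give
$$4\Vol(\am)\le\int_B\sigma_2(S_a)\le\lim\int_B\sigma_2(S_\epsilon)
=t^2\sigma_2(A)\Vol(B).$$
This is the first inequality in \eqref{two}.

If $t^2\sigma_2(A)\ge4$, integrate \eqref{supp} over $L$ and minimize over constant $Q$.
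We get $\int_L\Omega_3\le G(tA)\Vol(B)$, which is the second inequality.

Let $t^2\sigma_2(A)<4$. By \eqref{supp}, the mollification of
$\pi_*(\Omega_3(\xi)\|L\|)$ is at most $\tr(Q^2S_\epsilon)$ for every $Q$, and hence at
most $G(S_\epsilon)$. For small $\epsilon$, Lemma \ref{key} applies with
$D^2u=S_\epsilon/2$. Since $G$ is homogeneous of degree one,
$$\int_L\Omega_3\le\int_BG(S_\epsilon)\le\tfrac14\det(tA+\epsilon I)\Vol(B)
+2\int_B\kappa\bigl(\tfrac14\sigma_2(S_\epsilon)\bigr).$$
The function $\kappa$ is bounded and continuous, and it vanishes on
$\{0\}\cup[1,\infty)$. By Lemma \ref{sheets} and dominated convergence the last integral
tends to zero. Thus $m\le\frac14\deg A$.

\section{Proof of Theorem \ref{main}: convergence of the amoebas.}

\subsection{Cycles of small mass.}
Let $D_R\subset\R^3$ be the ball of radius $R$. Let $L$ be a special Lagrangian cycle of
phase $\vartheta$ in $D_R\times F$ with $\pi_*L=0$. The constants below depend only on
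$\Lambda$. We take $\epsilon_0>0$ small and $R\ge1/\epsilon_0$.

\begin{lem}\label{fibers}
If $E(D_{R/2})=0$, or if $\nu(D_R)\le\epsilon_0R$, then over $D_{R/2}$ the cycle $L$ is a
sum of fibers.
\end{lem}

\begin{proof}
The forms $\Omega_0,\Omega_1,\Omega_2$ are exact on $\R^3\times F$. So a compactly supported
special Lagrangian cycle there has mass $|\int\Omega_3|$. Hence its tangent planes are
vertical and its mass is an integer multiple of $\Vol(F)$.

If $E(D_{R/2})=0$, then the slices of $L$ by distance functions on the base vanish over
$D_{R/2}$. So for any center and almost every small radius, the part of $L$ over the ball
is a compactly supported cycle. Thus $\nu|_{D_{R/2}}$ is a finite sum of atoms, and the
constancy theorem gives the claim.

By monotonicity, a unit ball in $D_R$ centered on $\am$ has $\nu$-measure at least $c>0$.
So if $\nu(D_R)\le\epsilon_0R$, some sphere $\dd D_r$ with $R/2<r<R$ misses $\am$. The part
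of $L$ over $D_r$ is then a compactly supported cycle, and $E(D_r)=0$.
\end{proof}

\begin{lem}\label{clear}
If $\nu(D_R)\le\epsilon_0R^2$, then $E(D_{R/2})\le3\cos^2\vartheta\;\nu(D_R)$.
\end{lem}

\begin{proof}
Take $v$ from Lemma \ref{ronkin}. By \eqref{E}, the bound $E\le3\nu$ and the Poincar\'e
inequality, $v$ differs from its mean by at most $C\epsilon_0R^3$ in $L^1(D_R)$. By
\eqref{E} again, $v\in\Lambda$ on at least half of $D_R$. So after subtracting a lattice
vector from $v$, the function $f(r)=\int_{D_r}|v|$ satisfies $f(R)\le C\epsilon_0R^3$.

Put $\eta=\cos^2\vartheta\;\nu(D_R)$. By \eqref{E} and the divergence theorem,
$E(D_r)\le\eta+2f'(r)$ for almost every $r$. Suppose that $E(D_{R/2})>3\eta$. Then for
almost every $r\in(R/2,R)$ we have $f'(r)>\eta$, and so $E(D_r)\le3f'(r)$. The Sobolev
inequality for $v$, extended by zero outside $D_r$, gives
$\|v\|_{L^{3/2}(D_r)}\le Cf'(r)$. Outside $\am$ the non-zero values of $|v|$ are bounded
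below. Therefore
$$\Vol(D_r\cap\{v\ne0\})\le E(D_r)+C\int_{D_r}|v|^{3/2}\le C(f'+f'^{\,3/2}).$$
H\"older's inequality now yields $f\le C(f'^{\,4/3}+f'^{\,3/2})$. So
$f'\ge c\min\{f^{3/4},f^{2/3}\}$, and $f>0$ on $(R/2,R)$. Hence $f$ reaches the value $1$
within a bounded distance from $R/2$, and from there on $f^{1/3}$ grows at least linearly.
We get $f(R)\ge cR^3$, which is impossible for small $\epsilon_0$.
\end{proof}

\subsection{Part 2 of Theorem \ref{main}.}
By part 1, every point of $V$ is a limit of points of the amoebas. If $k=0$ then $V=B$ and
we are done. Let $k\ge1$, so that $\pi_*L_t=0$. Consider an embedded closed ball of radius
$r_0$ in $B\smallsetminus V$. Dilating by $1/t$ we get cycles in $D_R\times F$ with
$R=r_0/t$. By part 1,
$$\nu(D_R)=o(R^{3-k}).$$
The complement of an open neighborhood $W$ of $V$ is covered by finitely many concentric
balls of radii $r_0/8$. So it is enough to describe the cycles over $D_{R/8}$.

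If $k=2$ or $k=3$, then by Lemma \ref{fibers} only fibers occur there. For $k=3$ there are
none, since $\nu(D_R)\to0$. For $k=2$ there are none, since the phase of $L_t$ tends to
$\pi$ and fibers have phase $\pm\pi/2$.

Let $k=1$ and $p_2\ne0$. Then $\cos\vartheta=-t^2p_2/\M(L_t)$ is of exact order $1/R$.
Lemma \ref{clear} gives $E(D_{R/2})=o(1)$. Let $L^r$ be the part of the dilated cycle over
$D_r$. By the slicing and Cauchy--Schwarz inequalities,
$$\int_{R/4}^{R/2}\M(\dd L^r)\,dr\le\bigl(E(D_{R/2})\,\nu(D_{R/2})\bigr)^{1/2}=o(R).$$
Choose $r\in(R/4,R/2)$ with $\M(\dd L^r)=o(1)$. By the deformation theorem for a fixed
periodic cubical decomposition of $\R^3\times F$, we have $\dd L^r=\dd Y$ with $Y$ compactly
supported and $\M(Y)=o(1)$. The form $\operatorname{Re}\Omega=\Omega_0-\Omega_2$ is exact, so
$$\cos\vartheta\;\nu(D_r)=\int_{L^r}\operatorname{Re}\Omega
=\int_Y\operatorname{Re}\Omega=o(1).$$
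Thus $\nu(D_{R/4})=o(R)$. By Lemma \ref{fibers} only fibers occur over $D_{R/8}$, and there
are none because $\cos\vartheta\ne0$.

Finally let $k=1$ and $p_2=0$. Then $\vartheta=\pi/2$ for small $t$. By Lemmas \ref{clear}
and \ref{fibers}, $L_t$ is a sum of fibers over a neighborhood of $B\smallsetminus W$.
Suppose that $N$ of them, counted with multiplicity, lie over $B\smallsetminus W$. A fiber of
phase $\pi/2$ is oriented by $-\Omega_3$, so it has degree $-1$ over $F$. Removing these
fibers leaves a special Lagrangian cycle of phase $\pi/2$ with the same $A$ and with degree
$m+N$ over $F$. Once $t^2\sigma_2(A)\le4$, Theorem \ref{ineq} gives $m+N\le\frac14\deg A$.
This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{CC} L. Caffarelli, X. Cabr\'e, {\em Fully nonlinear elliptic equations},
AMS Colloquium Publications 43, 1995.
\bibitem{CLL} S.-K. Chiu, Y. Li, Y.-S. Lin, {\em From tropical curves to special
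Lagrangians}, arXiv:2509.04843.
\bibitem{CIL} M. Crandall, H. Ishii, P.-L. Lions, {\em User's guide to viscosity solutions
of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{DM} F. Denef, G. Moore, {\em Split states, entropy enigmas, holes and halos},
J. High Energy Phys. (2011), no. 11.
\bibitem{Fe} H. Federer, {\em Geometric measure theory}, Springer, 1969.
\bibitem{FT} S. Feyzbakhsh, R. P. Thomas, {\em Rank $r$ DT theory from rank $0$},
arXiv:2103.02915.
\bibitem{HL} R. Harvey, H. B. Lawson, {\em Calibrated geometries}, Acta Math. 148 (1982).
\bibitem{HS} G. Huisken, C. Sinestrari, {\em Convexity estimates for mean curvature flow
and singularities of mean convex surfaces}, Acta Math. 183 (1999).
\bibitem{Ki} J. King, {\em The currents defined by analytic varieties}, Acta Math. 127 (1971).
\bibitem{La} A. Lagerberg, {\em Super currents and tropical geometry}, Math. Z. 270 (2012).
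\bibitem{L1} Y. Li, {\em Special Lagrangian pair of pants}, arXiv:2310.15443.
\bibitem{L2} Y. Li, {\em Calibrated submanifolds, adiabatic limit, and gradient graphs},
arXiv:2608.19700.
\bibitem{Ma} D. Matessi, {\em Lagrangian submanifolds from tropical hypersurfaces},
arXiv:1804.01469.
\bibitem{Mi} G. Mikhalkin, {\em Examples of tropical-to-Lagrangian correspondence},
arXiv:1802.06473.
\bibitem{MR} G. Mikhalkin, H. Rullg{\aa}rd, {\em Amoebas of maximal area},
Internat. Math. Res. Notices (2001), no. 9, 441--451.
\bibitem{PR} M. Passare, H. Rullg{\aa}rd, {\em Amoebas, Monge-Amp\`ere measures, and
triangulations of the Newton polytope}, Duke Math. J. 121 (2004).
\bibitem{SYZ} A. Strominger, S.-T. Yau, E. Zaslow, {\em Mirror symmetry is T-duality},
Nuclear Phys. B 479 (1996).
\bibitem{To} Y. Toda, {\em Bogomolov-Gieseker type inequality and counting invariants},
arXiv:1112.3411.
\end{thebibliography}

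\end{document}
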